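\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}

\newcommand\eps{\epsilon}
\newcommand\ra{\rightarrow}
\newcommand\core{\mathcal C}

\begin{document}

\title[Tameness of coarsely hyperbolic $3$-manifolds]
{Tameness of coarsely hyperbolic $3$-manifolds by PL-methods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complete aspherical Riemannian $3$-manifold with finitely
generated fundamental group is the interior of a compact manifold whenever its
universal cover has bounded geometry and satisfies a linear isoperimetric
inequality. No sign is imposed on the curvature, and parabolics are allowed.
Thus Marden's tameness conjecture is a consequence of large-scale geometry.
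We enclose geodesic loops in an immersed compact core and reduce the boundary
of that core by towers and graph separators. This exhausts the coarse convex
core by regions of bounded boundary area. A coarse interpolation of surfaces
then gives tameness.
\end{abstract}

\maketitle
\tableofcontents

Marden \cite{Ma} asked whether a complete hyperbolic $3$-manifold with finitely
generated fundamental group is \emph{tame}, that is, homeomorphic to the
interior of a compact manifold. Bonahon \cite{Bon} proved this for freely
indecomposable groups, and Agol \cite{Ag} and Calegari--Gabai \cite{CG} proved it
in general. Other approaches are due to Choi \cite{Ch}, Soma \cite{So} and
Bowditch \cite{Bow1}, the last of whom treats pinched negative curvature.

All of these arguments use a local curvature bound. Such a bound survives when
one branches along a geodesic or passes to a $2$-convex submanifold, and it then
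controls convex hulls in covering spaces. Choi proposed carrying PL-methods over
to polyhedral manifolds and to complexes that come from groups. There, negative
curvature is often visible only at large scale, and nothing guarantees that it
survives these operations. Large-scale methods have given tameness for covers of
compact manifolds associated with trivial or quasiconvex subgroups
\cite{BM,Mi}, where degenerate ends do not occur. We show that large-scale
negative curvature suffices for every finitely generated group.

In this paper $M$ is a complete, connected, noncompact, aspherical Riemannian
$3$-manifold without boundary, $X$ is its universal cover, and
$\Gamma=\pi_1(M)$ is finitely generated. We call $M$ \emph{coarsely hyperbolic}
if the following hold.
\begin{itemize}
\item[(H1)] $X$ has bounded geometry: $|\sec|\le 1$, and the injectivity radius
of $X$ is positive.
\item[(H2)] $X$ is Gromov hyperbolic.
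\item[(H3)] For each $r$ there is $r'$ such that every loop in a ball
$B(x,r)\subset X$ contracts in $B(x,r')$.
\end{itemize}
Given (H1), conditions (H2) and (H3) together are equivalent to a linear
isoperimetric inequality for loops in $X$ \cite{Gr,BH}. We assume nothing about
the injectivity radius of $M$, which may have cusps and arbitrarily short closed
geodesics.

Fix $x_0\in X$. Let $\tilde H$ be the union of all geodesic segments with
endpoints in $\Gamma x_0$. Its image $H\subset M$ is the \emph{coarse convex
core}. We write $N_\rho$ for the closed $\rho$-neighborhood.

\begin{thmA}
Let $M$ be coarsely hyperbolic and let $\rho>0$. There is a constant $A$ such
that every compact subset of $N_\rho(H)$ lies in a compact $3$-submanifold whose
boundary has area at most $A$ and second fundamental form bounded by $A$.
\end{thmA}

\begin{thmB}
If $M$ is coarsely hyperbolic, then $M$ is tame.
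\end{thmB}

Theorem B contains the tameness theorem for hyperbolic and for pinched
negatively curved $3$-manifolds, with cusps, and the proof does not use that
theorem. Here are two further cases.

\begin{corC}
An open $3$-manifold with finitely generated fundamental group is tame if
\begin{itemize}
\item[(a)] it has a complete metric of bounded curvature without conjugate
points whose universal cover is Gromov hyperbolic, or
\item[(b)] it is aspherical and has a triangulation of bounded valence in which
every null-homotopic edge loop of length $\ell$ bounds a disk with $O(\ell)$
triangles.
\end{itemize}
\end{corC}

Indeed, in (a) the exponential maps of $X$ are diffeomorphisms. In (b) there are
finitely many local models, and smoothing them compatibly gives a metric of
bounded geometry that is bi-Lipschitz to the equilateral one.

Condition (H3) cannot be dropped, since the Whitehead manifold with a periodic
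metric on its end satisfies (H1) and (H2). Asphericity cannot be dropped either,
as the universal cover of $(S^1\times S^2)\#(S^1\times S^2)$ shows. Our proof
needs (H1), and we make no claim without it.

There are three parts. Part 1 contains the coarse geometry. In Part 2 we prove
Theorem A, using immersed cores in place of the negatively curved covers of
\cite{Ag,Ch}. In Part 3 we deduce Theorem B. We assume that $M$ is orientable.
This is harmless, because Part 2 takes place in a finite cover and the criterion
for tameness used in Part 3 descends from the orientation cover. We use Scott's
core theorem \cite{Sc}, the Poincar\'e conjecture, and the residual finiteness
of $\Gamma$ \cite{He}.

\part{Hulls in coarsely hyperbolic spaces}

\section{Introduction to Part 1}

After recalling some standard facts, we prove two linear bounds. The hull of
$n$ points branches at $O(n)$ places, and a connected complex with $n$ vertices
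can be made simply connected by adding $O(n)$ cells.

\section{Preliminary}

The letter $C$ denotes constants that depend only on $X$, unless another
dependence is shown. \emph{Near} means within such a distance. Geodesics in $X$
are minimizing. The \emph{hull} of a set is the union of the geodesics with
endpoints in it. A sequence of subsets of $M$ or $X$ \emph{escapes} if its
images in $M$ leave every compact set. Fix an integer $\delta\ge1$ such that
Gromov products satisfy $(a|b)_o\ge\min\{(a|z)_o,(z|b)_o\}-\delta$.

The group $\Gamma$ is torsion-free and acts properly. So its nontrivial elements
are loxodromic or parabolic, the stabilizer of the fixed pair of a loxodromic is
cyclic, and the stabilizer $P_\xi$ of a parabolic point $\xi$ contains no
loxodromics. Put $d_\gamma(x)=d(x,\gamma x)$. The following hold for a suitable
constant $c$; see \cite{BH,CDP}.

\begin{itemize}
\item[(F1)] Geodesic $k$-gons, with ideal vertices allowed, are $C(k)$-thin.
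Hence, by (H3), a finite geodesic $k$-gon contracts within $C(k)$ of its sides,
and any loop contracts within $c$ of its geodesic cone to any point of
$X\cup\partial X$.
\item[(F2)] If $z\in[x,y]$, then
$d_\gamma(z)\le\max\{d_\gamma(x),d_\gamma(y)\}+c$. If $\gamma\xi=\xi$, then
$d_\gamma\le d_\gamma(x)+c$ on $[x,\xi)$, and for parabolic $\gamma$ we have
$d_\gamma\le c$ on a tail of this ray. Call $x$ \emph{almost minimal} for
$\gamma$ if $d_\gamma(x)\le\inf d_\gamma+c$. The midpoint of any $[x,\gamma x]$
is almost minimal. If $\gamma$ is loxodromic, the sublevel sets of $d_\gamma$
have compact image in $M$, and the points of a line joining its fixed points are
almost minimal for all its powers.
\item[(F3)] There is $\eps_0>0$ such that, for all points $o,z_0,\dots,z_k$,
\[ e^{-\eps_0(z_0|z_k)_o}\le 4\sum_{i=1}^k e^{-\eps_0(z_{i-1}|z_i)_o}. \]
\end{itemize}

A point is \emph{$\eta$-thin} if a nontrivial element moves it less than $\eta$.
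By the Margulis lemma for spaces of bounded packing
\cite[Corollary 11.17]{BGT}, there is $\mu>0$ such that the elements moving a
given point less than $\mu$ generate a virtually nilpotent group. The nontrivial
ones therefore have the same fixed points at infinity, and these are constant on
a connected $\mu$-thin set. The $\mu$-thin points belonging to one loxodromic
pair have relatively compact image in $M$, called a \emph{tube}. For
$\eta\le\mu$, let $\Theta_\eta(\xi)$ be the set of $\eta$-thin points belonging
to the parabolic point $\xi$.

\begin{lem}\label{lem:thin}
Given $\eta$ and $r$, there is $\eta'$ with the following property. If
$\gamma\ne1$ fixes $\xi$ and $d_\gamma(x)<\eta'$, then each point within $r$ of
$[x,\xi)$ is moved less than $\eta$ by a nontrivial power of $\gamma$. For any
parabolic $\gamma$, the same holds for a tail of any ray to its fixed point.
\end{lem}
\begin{proof}
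By (F2), as many powers of $\gamma$ as we like move such a point $w$ by at most
$2r+c+1$. By (H1), two of the points $\gamma^kw$ are less than $\eta$ apart.
\end{proof}

In particular $P_\xi$ contains no nonabelian free group, since suitable powers
of any two of its elements move a common point less than $\mu$.

\begin{lem}\label{lem:escape}
Suppose that $z_n$ escapes, $\gamma_n\ne1$ fixes $\xi_n$, and
$d_{\gamma_n}(z_n)$ is bounded. Then the rays $[z_n,\xi_n)$ escape. Hence an
escaping sequence of connected $\mu$-thin sets has escaping hulls.
\end{lem}
\begin{proof}
Otherwise we may translate infinitely many of the rays to meet one compact set.
By (F2) we may then assume that $\gamma_n=\gamma$ and $\xi_n=\xi$. The points
$z_n$ subconverge to a second fixed point of $\gamma$. So $\gamma$ is
loxodromic, and $z_n$ does not escape, by (F2). For the last statement, the hull
of a set is near its cone to any point at infinity.
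\end{proof}

\section{Centers and fillings}

A point is an \emph{$r$-center} of $F\subset X$ if it is within $r$ of all three
sides of a triangle with vertices in $F$.

\begin{lem}\label{lem:centers}
The $r$-centers of a set $F$ of $n$ points are covered by $Cn$ balls of radius
$C(r)$.
\end{lem}
\begin{proof}
Fix $o\in F$ and take products at $o$. Let $m(a,b)$ be the point of $[o,a]$ at
distance $(a|b)$ from $o$. Comparing four points with a tree shows that every
$r$-center is within $C(r)$ of some $m(a,b)$ with $a,b\in F$. There are $n$
points $m(a,a)$.

Say that a pair of distinct points has level $t\in\mathbb Z$ if
$t\le(a|b)<t+1$. Choose a maximal family of pairs of level $t$ such that points
from different pairs have product less than $t$, and let $k_t$ be its size. By
maximality, for each pair of level $t$ the point $m(a,b)$ is near the
corresponding point of a chosen pair. So it suffices to bound $\sum k_t$.

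Let $n(s)$ be the largest size of a subset of $F$ with pairwise products less
than $s$. Take a largest subset for $s=t-2\delta$. For each chosen pair, at most
one point of this subset has product at least $t$ with a member of the pair.
Delete these points and add all the chosen pairs. This shows that
$n(t+1)\ge n(t-2\delta)+k_t$. Summing gives $\sum k_t\le(2\delta+1)n$.
\end{proof}

A triangulation is \emph{uniform} on a set if the simplices meeting that set
have diameter at most $1$ and are $C$-bi-Lipschitz to standard simplices. A
\emph{complex over} a triangulated manifold is a $\Delta$-complex with a map to
the manifold that takes each simplex isomorphically onto a simplex.

\begin{lem}\label{lem:fill}
Let $J$ be a connected subcomplex, with $n$ vertices, of a triangulation of $X$
that is uniform near the hull of $J$. Then $J$ is contained in a simply
connected complex $T(J)$ over $X$ that has at most $Cn$ vertices and maps near
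the hull of $J$.
\end{lem}
\begin{proof}
Fix a vertex $o$ of $J$. For each vertex $a$, choose an edge path that follows
$[o,a]$, and let $Q$ be the union of these paths. As $b$ runs through $J$ from
$o$ to $a$, the product $(a|b)_o$ goes from $0$ to $d(o,a)$ in steps of size at
most $1$. So every point of $Q$ is a $C$-center of the vertex set of $J$. By
Lemma \ref{lem:centers}, $Q$ has at most $Cn$ vertices.

Let $Q'$ be the union of all edge paths of length at most $C_1$ that start on
$Q$, where $C_1$ is large. It contains the $1$-skeleton of $J$ and has at most
$Cn$ vertices. Join each of its vertices to $o$ by a short path followed by an
initial segment of a chosen path. For adjacent vertices these two routes fellow
travel, and the rungs between them lie in $Q'$. Hence $\pi_1(Q')$ is normally
generated by loops of length at most $C$. There are at most $Cn$ such loops.
Each has a van Kampen diagram of bounded size, by (H3) and because there are
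finitely many types of bounded subcomplexes. Attach these diagrams to
$J\cup Q'$.
\end{proof}

\part{Immersed cores of bounded area}

\section{Introduction to Part 2}

An embedded submanifold containing a given family of geodesics may, a priori,
need a boundary of large genus. An immersed one can be chosen homotopy
equivalent to $M$, and then the genus is bounded. If its boundary has large
area, a separator theorem cuts the boundary into bounded pieces along curves of
relatively small total length. We fill in these curves. Either many sheets
become identified, or the fillings cut off caps that we can remove. In both
cases the area decreases.

The tower we use goes back to Papakyriakopoulos \cite{Pa} and, for complexes, to
Howie \cite{Ho}. Simply connected immersed neighborhoods of compact sets appear
in the work of Po\'enaru \cite{Po}. Comparing a cap with the hull of its
boundary curve is an idea from Agol's area estimate for convex cores \cite{Ag}.

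\section{Immersed complexes}

Let $M'\ra M$ be a triangulated cover of finite degree $q$, with group
$\Gamma'$. In this part, complexes are over $M'$.

For a vertex $v$ of a complex $Z$, a simplex of $M'$ at the image of $v$ is
\emph{missing at $v$} if it is not the image of a simplex at $v$. Let $a(v)$ be
the number of missing simplices, and call $v$ \emph{full} if $a(v)=0$. The
\emph{area} of $Z$ is $a(Z)=\sum_v a(v)$.

A simplicial complex $Y$ is \emph{immersed} if its map is injective on each
vertex star. For a simplex $\sigma$ of $M'$, let $h_\sigma$ be the $3$-cell dual
to its barycenter in the barycentric subdivision. Take one copy of this cell for
each simplex of $Y$, and glue the copies according to the face relations of
$Y$. The result is a $3$-manifold $N(Y)\simeq Y$ immersed in $M'$, which is
locally the usual regular neighborhood. Its boundary is made of \emph{tiles}
$h_\sigma\cap h_\tau$, where $\sigma\in Y$ and $\tau$ has no lift containing
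$\sigma$. The cell $h_v$ meets $\partial N(Y)$ exactly when $v$ is not full. A
map $Y\ra Y'$ over $M'$ induces a map $N(Y)\ra N(Y')$ that is a homeomorphism on
each cell.

\begin{lem}[Towers]\label{lem:tower}
Let $Z$ be a finite connected complex such that $\pi_1(Z)\ra\Gamma'$ is an
isomorphism. Then $Z\ra M'$ factors through a finite aspherical immersed complex
$Y$ with the same fundamental group, in such a way that every vertex outside the
image of $Z$ is full. In particular, $a(Y)\le a(Z)$.
\end{lem}
\begin{proof}
Put $Y_0=M'$. Suppose that $Z$ maps to an aspherical immersed complex $Y_k$,
inducing an isomorphism on $\pi_1$, and let $I_k$ be the image. The manifold
$N(Y_k)$ is irreducible. If a sphere in $N(I_k)$ bounds no ball in $N(I_k)$, add
the ball that it bounds in $N(Y_k)$. This adds whole complementary components,
whose vertices are full. After finitely many steps we obtain a finite aspherical
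subcomplex $I_k^+$, and $\pi_1(I_k)\ra\pi_1(I_k^+)$ is onto.

If $\pi_1(Z)\ra\pi_1(I_k^+)$ is onto, take $Y=I_k^+$. Otherwise let $Y_{k+1}$ be
the cover of $I_k^+$ associated with $\pi_1(Z)$, and lift $Z$ to it. Since $I_k$
does not lift, $I_{k+1}$ has more simplices than $I_k$. Their number is bounded
by the size of $Z$, so the process stops.
\end{proof}

Fix generators $s_1,\dots,s_r$ of $\Gamma$, and let $\mathcal S\subset\Gamma$ be
any finite set containing them. Map the Cayley graph $\tilde G$ of
$(\Gamma,\mathcal S)$ to $X$, equivariantly under $\Gamma'$. We send $\gamma$ to
a vertex near $\gamma x_0$, and each edge to an edge path that follows the
corresponding geodesic. Let $G=\tilde G/\Gamma'$, subdivided to be a complex.

A \emph{model} is a complex $Z$ as in Lemma \ref{lem:tower}, together with a
lift $G\ra Z$. An \emph{immersed core} is a model that is aspherical and
immersed. The vertices on the paths for $s_1,\dots,s_r$ are \emph{marked}. From
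now on in this part, $C$ may depend on $s_1,\dots,s_r$, but not on $\mathcal S$
or $M'$. There are at most $Cq$ marked vertices.

\section{Trimming}

In this section we assume that the triangulation is uniform wherever the
constructions take place. This is arranged in Section \ref{sec:thmA}.

Let $Y$ be an immersed core, and let $B$ be a set of vertices that contains the
marked ones. A \emph{cap} is a finite component $V$ of the graph obtained from
the $1$-skeleton of the universal cover $\tilde Y$ by deleting the preimage
$\tilde B$ of $B$. Let $\partial V$ consist of the simplices in the closed star
of $V$ that are disjoint from $V$. Its vertices lie in $\tilde B$.

\begin{lem}\label{lem:barrier}
If $\partial V$ has $n$ vertices, then the vertices of $V$ that lie on
$\tilde G$ have at most $Cn$ images in $X$.
\end{lem}
\begin{proof}
Let $v\in V$ lie on the path $p$ of an edge of the Cayley graph, with endpoints
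$o_1,o_2$. Pull back the $1$-Lipschitz function $h(y)=(y|o_2)_{o_1}$ from $X$ to
$\tilde Y$. It increases along $p$ up to a bounded error. Put $t=h(v)$. The
endpoints of $p$ are marked, so the passage of $p$ through $V$ that contains $v$
begins and ends at vertices $z_1,z_2\in\partial V$.

We claim that $|h(z)-t|\le C$ for some vertex $z$ of $\partial V$. Suppose not.
Let $\omega$ be the mod $2$ cochain that is $1$ exactly on the edges of $V$
joining $\{h\le t\}$ to $\{h>t\}$. A triangle containing such an edge has no
vertex in $\partial V$, so all its vertices are in $V$. Thus $\omega$ is a
cocycle. The passage from $z_1$ to $z_2$ goes from far below $t$ to far above
$t$, and no other passage reaches the level $t$. So $\omega(p)=1$. But $o_1$ and
$o_2$ are also joined by a path of marked vertices, on which $\omega$ vanishes.
This is impossible, because $\tilde Y$ is simply connected.

The claim shows that, in $X$, the point $v$ is a $C$-center of
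$\{z_1,z_2,z\}$. Now apply Lemma \ref{lem:centers}.
\end{proof}

\begin{lem}\label{lem:trim}
Let $\mathcal V$ be a $\Gamma'$-invariant family of caps. There is an immersed
core of area at most $C|B|+\sum a(v)$, where $v$ runs over the vertices of $Y$
not covered by $\mathcal V$.
\end{lem}
\begin{proof}
Delete from $\tilde Y$ the open stars of the caps in $\mathcal V$. For each such
cap $V$, take the image in $X$ of $\partial V$ together with the edges of
$\tilde G$ that meet $V$. For each component $J$ of this image, glue in $T(J)$
by the natural map from the corresponding part of $\partial V$. Do this
equivariantly, which is possible because caps have trivial stabilizers. The
graph $\tilde G$ lifts to the result. Let $\tilde Z$ be the component containing
it.

To see that $\tilde Z$ is simply connected, add for each $V$ a new vertex,
joined by one edge to each of its complexes $T(J)$. These now form one simply
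connected complex $T_V$. The natural map on the undeleted part of $\tilde Y$
extends over the $2$-skeleton, sending the closed star of $V$ into $T_V$. That
star is connected, so every loop in the enlarged complex is homotopic to the
image of a loop in $\tilde Y$. Hence the enlarged complex is simply connected.
So is each component that remains when the new edges are removed.

Thus $Z=\tilde Z/\Gamma'$ is a model. Each vertex of $\tilde B$ is adjacent to
at most $C$ caps. By Lemmas \ref{lem:barrier} and \ref{lem:fill}, we have added
at most $C|B|$ vertices. Among the remaining old vertices, only those in $B$
have lost simplices. This bounds $a(Z)$, and Lemma \ref{lem:tower} completes the
proof.
\end{proof}

We need the following consequence of the separator theorem of
Aleksandrov--Djidjev \cite{AD}. For each $\eps>0$ there is $R_\eps$ such that,
if a graph with $n$ vertices embeds in a closed orientable surface of total
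genus at most $n/R_\eps$, then deleting at most $\eps n$ suitable vertices
leaves components with at most $R_\eps$ vertices.

\begin{prop}\label{prop:reduce}
There are constants $A_0$ and $R$, independent of $\mathcal S$ and $M'$, with
the following property. Let $Y$ be an immersed core with $a(Y)\ge A_0q$, and
suppose that no essential loop of length at most $R$ in $M'$ meets the image of
$N(Y)$. Then there is an immersed core of area at most $a(Y)-q$.
\end{prop}
\begin{proof}
Put $a=a(Y)$. We choose a small $\eps$ at the end, and then $R$ and $A_0$ in
terms of $\eps$. The constants $C$ and $C_i$ do not depend on these choices.

\emph{Cutting the boundary.} The surface $\Sigma=\partial N(Y)$ has between $a$
and $Ca$ tiles. Its total genus is at most $b_1(\Gamma')\le rq$. Apply the
separator theorem to the adjacency graph of the tiles. If $A_0$ is large, we
obtain a set $Q$ of at most $\eps a$ tiles whose removal leaves components
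$\Pi_j$ of size bounded in terms of $\eps$. If $R$ is large, each $\Pi_j$ lifts
to $N(\tilde Y)$. Regard $\Pi_j$ as a mod $2$ chain. The cycles $\partial\Pi_j$
run along $Q$, so their total length is at most $C\eps a$.

\emph{Filling.} Each connected component $\beta$ of $\partial\Pi_j$ lies in
$N(J_\beta)$ for a connected subcomplex $J_\beta\subset\tilde Y$ whose size is
at most $C$ times the length of $\beta$. Apply Lemma \ref{lem:fill} to the image
of $J_\beta$ in $X$, and glue the resulting complex $T_\beta$ to $Y$ along
$J_\beta$. Since $J_\beta$ is connected and $T_\beta$ is simply connected, this
adds no generators to the fundamental group. We therefore obtain a model. Let
$Y'$ be the immersed core that Lemma \ref{lem:tower} produces from it, and write
$v\mapsto v'$ for the map $Y\ra Y'$.

Call a non-full vertex $v$ of $Y$ \emph{changed} if $a(v')<a(v)$, or if another
non-full vertex has the same image. If $k$ vertices are changed, then
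\[ a(Y')\le a-k/2+C_1\eps a. \]
If $k\ge2(C_1+1)\eps a$, then $a(Y')\le(1-\eps)a$, and we are done provided that
$A_0\ge1/\eps$. So assume that $k$ is smaller. Let $B\subset Y'$ consist of the
marked vertices, the images of the changed vertices, and the images of the
vertices of the $T_\beta$. Then $|B|\le C(\eps a+q)$.

\emph{Finding caps.} Work in the contractible manifold $N(\tilde Y')$. Each
$\beta$ bounds a mod $2$ cellular chain in the thickened image of $T_\beta$.
Adding these chains to the image of $\Pi_j$ gives a $2$-cycle $z_j$. Write
$z_j=\partial b_j$, where $b_j$ is a finite sum of cells $h_\sigma$.

Let $v$ be a vertex of $\tilde Y$ such that $v'\notin\tilde B$ and some tile
$h_v\cap h_\tau$ belongs to $\Pi_j$. Since $v$ is unchanged, this tile maps to a
boundary tile of $N(\tilde Y')$, and no other tile has the same image. So the
image occurs in $z_j$, and $h_{v'}$ occurs in $b_j$.

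Next let $e$ be an edge of $\tilde Y'$ with an endpoint $u\notin\tilde B$. The
face $h_u\cap h_e$ does not lie in the thickened image of any $T_\beta$. It is
not the image of a tile either, since the vertex carrying that tile would be
changed. So it does not occur in $z_j$, and $h_u$ and $h_e$ have the same
coefficient in $b_j$. It follows that $b_j$ contains the cell of every vertex
that can be reached from $v'$ without meeting $\tilde B$. Hence $v'$ lies in a
cap.

\emph{Removing caps.} Apply Lemma \ref{lem:trim} to these caps and their
translates. A non-full vertex of $Y'$ that they do not cover either lies in $B$
or comes from a non-full vertex of $Y$ all of whose tiles are in $Q$. So the new
immersed core has area at most $C_2(\eps a+q)$. Take $\eps=1/(4C_2)$ and
$A_0\ge4C_2+2$. The new area is then at most $a/2\le a-q$.
\end{proof}

\section{The proof of Theorem A}\label{sec:thmA}

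\subsection{Choosing the cover}
Let $W\subset M$ be compact. Only finitely many conjugacy classes are
represented by loops of length at most $R$ that pass near $W$. By residual
finiteness there is a finite regular cover $M'$ to which none of the nontrivial
ones lifts. This cover has a triangulation that is uniform over $W$. Indeed,
smooth the Lipschitz function $\min\{1,\text{injectivity radius}\}$ at its own
scale, and divide the metric by the square of the result. The new metric has
bounded geometry and is bi-Lipschitz to the old one over $W$, with constants
depending only on $X$. A manifold of bounded geometry has a triangulation with
small, uniformly bi-Lipschitz simplices, where the constants depend only on the
geometric bounds and the chosen scale \cite{At,Bow2}.

We must choose $W$ before we know $M'$. Suppose that $Y$ lies over a compact set
$W_0$. We claim that the constructions of Proposition \ref{prop:reduce} take
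place over a compact set $W_0^+$ that is independent of $M'$ and of its
triangulation. Each $T_\beta$ stays within a bounded distance of $Y$. An
immersed compact region lies in the union of the image of its boundary and the
bounded complementary components of that image. Applied in $M'$, this controls
the output of Lemma \ref{lem:tower}. Applied in $X$ to $b_j$, whose boundary has
bounded diameter, it confines the caps up to translation to a fixed compact
subset of $X$. It therefore confines the hulls used in Lemma \ref{lem:trim}.
This proves the claim.

Now fix $\mathcal S$. The group $\Gamma$ has a finite presentation on
$\mathcal S$ \cite{Sc}. Filling the lifts of the relators in $G$ by Lemma
\ref{lem:fill} and applying Lemma \ref{lem:tower} gives an immersed core of area
at most $A_1q$ lying over a compact set $W_0$. Here the integer $A_1$ and the
set $W_0$ depend on $\mathcal S$ but not on $M'$. Put $W_{k+1}=W_k^+$, and
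choose $M'$ as above for $W_{A_1+1}$. After at most $A_1$ applications of
Proposition \ref{prop:reduce}, we reach an immersed core $Y$ with $a(Y)<A_0q$.

\subsection{Descending to $M$}
Let $K\subset N_\rho(H)$ be compact. Choose $\mathcal S$ so that $K$ lies within
$\rho+1$ of the images of the geodesics $[x_0,sx_0]$, $s\in\mathcal S$, and take
$M'$ and $Y$ as above. Let $O\subset M'$ be the $(\rho+C)$-neighborhood of the
image of $N(Y)$. It contains the whole preimage of $K$. Its frontier lies within
$\rho+C$ of the images of the non-full vertices, so
$\operatorname{Vol}N_2(\partial O)\le C(\rho)q$.

For $x\in M$, let $u(x)$ be the proportion of the lifts of $x$ that lie in $O$.
Then $u$ has compact support and equals $1$ on $K$. Lifting paths shows that the
oscillation of $u$ on $B(x,2)$ is at most the proportion of lifts of $x$ in
$N_2(\partial O)$. Hence
\[ \int_0^1\operatorname{Vol}\big(N_1\{u>t\}-\{u>t\}\big)\,dt
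\le\int_M\operatorname*{osc}_{B(x,2)}u\,dx\le C(\rho). \]
So for some $t<1$ the set $E=\{u>t\}$ contains $K$ and satisfies
$\operatorname{Vol}(N_1(E)-E)\le C(\rho)$.

The chopping theorem of Cheeger--Gromov \cite[Theorem 0.1]{ChG} says that, when
$|\sec|\le1$, there is a submanifold between $E$ and $N_1(E)$ whose boundary has
area at most $C\operatorname{Vol}(N_1(E)-E)$ and second fundamental form bounded
by $C$. This proves Theorem A. \qed

\part{The proof of tameness}

\section{Outline of the proof}

By Tucker's theorem \cite{Tu}, an irreducible orientable open $3$-manifold is
tame if every component of the complement of every compact polyhedron has
finitely generated fundamental group. By van Kampen's theorem it suffices to
check large compact sets. So fix an irreducible compact core $\core$ containing
the image of $x_0$, a compact connected submanifold $K$ containing $\core$ in
its interior, and the closure $U$ of an unbounded component of $M-K$. Its
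boundary is connected, because $K$ carries $\Gamma$.

Call a connected subset of $U$ \emph{small} if the image of its fundamental
group lies in a finitely generated subgroup of $\pi_1(U)$. We assume that $U$ is
not small and derive a contradiction.

\begin{description}
\item[Step 1] There are finitely many cusps, and those in $U$ are small.
\item[Step 2] We find a ray along which the failure of smallness persists.
\item[Step 3] Theorem A gives escaping straight surfaces that cross this ray
essentially. We choose them with least complexity.
\item[Step 4] Such surfaces satisfy a coarse bounded diameter lemma.
\item[Step 5] We move them back into a fixed compact set, apart from the cusps,
and finish with a degree argument.
\end{description}

Steps 4 and 5 are coarse versions of the interpolation and covering arguments of
Thurston, Canary and Minsky \cite{Th,Ca,CM} and of Souto's argument in
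\cite{Sou}.

\section{The proof of Theorem B}

\subsection{Cusps}
Take $\eta\le\mu/2$, and let $\Theta^*(\xi)$ be the union of the rays from
$\Theta_\eta(\xi)$ to $\xi$. Points within $2c$ of some $\Theta^*(\xi)$, and
their images in $M$, are \emph{deep}. Choose, equivariantly, connected
submanifolds $D(\xi)$ between the $10c$- and $11c$-neighborhoods of
$\Theta^*(\xi)$. By Lemma \ref{lem:thin}, we can take $\eta$ so small that all
points near $D(\xi)$ lie in $\Theta_\mu(\xi)$ and do not lie over $K$. Here
``near'' refers to the finitely many constants, depending only on $X$, that
occur below.

Let $M_0$ be the component containing $K$ of the complement of the images of the
interiors of the $D(\xi)$. The closures of the components of $M-M_0$ are the
\emph{cusps}.

Fix $\rho$ much larger than $c$ and the diameter of $K$. Theorem A gives compact
connected submanifolds $\Omega_n\supset K$, with uniform bounds on their
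boundaries, that eventually contain each compact subset of $N_\rho(H)$. Fill in
their bounded complementary components. Each component of $\partial\Omega_n$
then cuts off an end of $M$, so their number is bounded. Their genera are
bounded by the Gauss--Bonnet theorem. A small intrinsic disk about a point of
$\partial\Omega_n$ that is not $\eta/2$-thin has definite area. So these points
are covered by a bounded number of disks of diameter less than $\eta/10$, which
we call \emph{patches}.

Let $\Delta\subset\Gamma$ be the image of the fundamental group of the component
of $\partial\core$ that faces $U$. It contains the image of $\pi_1(U)$. By the
loop theorem, $\Delta$ is a free product of closed orientable surface groups and
a free group.

\begin{lem}\label{lem:cusps}
There are finitely many orbits of parabolic points. The cusps in $U$ are small,
and $\pi_1(U\cap M_0)\ra\pi_1(U)$ is onto.
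\end{lem}
\begin{proof}
Take rays from $x_0$ to $k$ inequivalent parabolic points $\xi_i$. They lie in
$N_\rho(\tilde H)$, and their images are proper by Lemma \ref{lem:thin}. For
large $n$, the $i$th ray leaves $\Omega_n$ within the image of
$\Theta_{\eta/2}(\xi_i)$. The boundary component that it crosses either stays in
this image or has a patch in the image of $\Theta_\mu(\xi_i)$. This bounds $k$.

If $D(\xi)$ lies over $U$, then $P_\xi$ is conjugate into $\Delta$ and has no
nonabelian free subgroup. So it is $\mathbb Z$ or $\mathbb Z^2$. The preimage of
$M_0$ is connected and $X$ is simply connected, so each lifted cusp has a
connected frontier, lying on one $D(\xi)$. A ray to $\xi$ from a point of this
lifted cusp stays in it until it meets $D(\xi)$, and afterwards stays near
$D(\xi)$. By (F1), every loop in the lifted cusp contracts without passing over
$K$. Both remaining statements follow.
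\end{proof}

\subsection{A wild ray}
Choose an exhaustion $K=K_0\subset K_1\subset\cdots$ by compact connected
submanifolds transverse to $\partial M_0$, with $N_1(K_j)\subset K_{j+1}$. For
each $j$ the set $(U\cap\operatorname{int}M_0)-K_j$ has finitely many
components. By Lemma \ref{lem:cusps}, one of them is not small. K\"onig's lemma
gives nested components $V_1\supset V_2\supset\cdots$, none of them small.
Choose a proper ray $\lambda$ in $(K\cup U)\cap\operatorname{int}M_0$ that
starts in the interior of $K$ and has a tail in each $V_j$.

\begin{lem}\label{lem:meets}
Every $V_j$ meets $N_\rho(H)$.
\end{lem}
\begin{proof}
Suppose that $V_j$ does not. Lift a loop in $V_j$, and move each of its points
along a shortest path toward $\tilde H$ until it is at distance $\rho$. Since
$\tilde H$ is quasiconvex, nearby points have nearby paths. By (H3) this gives a
homotopy, which stays in $U$ by the choice of $\rho$. Each path leaves $V_j$, so
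it meets the preimage of $K_j$ or some $D(\xi)$. In the first case it ends over
a fixed compact set. In the second case it ends near $D(\xi)$, because $\xi$ is
a limit point of $\tilde H$, and so the shortest path to $\tilde H$ follows the
ray to $\xi$.

Thus all loops in $V_j$ at a fixed base point are moved into the union of a
fixed compact set and the images of bounded neighborhoods of the $D(\xi)$. These
images are disjoint, finite in number, and small by the proof of Lemma
\ref{lem:cusps}. Hence $V_j$ is small, a contradiction.
\end{proof}

In particular $\Gamma\ne1$. So $K$ lies in no ball, and $U$ is aspherical.

\subsection{Escaping surfaces}
A \emph{surface} is a map of a compact connected oriented surface $S$ into $M-K$
that sends $\partial S$ to deep points. Homotopies keep $\partial S$ inside the
cusps. The \emph{degree} of a surface is its intersection number with $\lambda$.
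A surface of nonzero degree lies in $U$. Spheres, and surfaces homotopic into a
cusp, have degree zero. If $S$ has genus $g$ and $p$ boundary curves, its
\emph{complexity} is $3g+p$.

A \emph{placement} on $S$ consists of a homomorphism $\phi:\pi_1(S)\ra\Gamma$
and data of one of the following two kinds.
\begin{itemize}
\item $S$ is closed of positive genus, and we are given a one-vertex
triangulation $\tau$ and a point $x\in X$. An edge $e$ is sent to
$[x,\phi(e)x]$.
\item $S$ has boundary, $\chi(S)<0$, the peripheral elements are nontrivial
parabolics, and we are given an ideal triangulation $\tau$. A lifted edge is
sent to a line joining the two corresponding parabolic points. It is
\emph{void} if these points coincide.
\end{itemize}
The \emph{trace} is the image of these geodesics in $M$. A sequence of
placements \emph{escapes} if its traces do.

A placement whose trace is far from $K$ is realized by a surface. We truncate
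the lines far out, send the boundary and the void edges far out among the deep
points, and fill the triangles by (F1). Two placements are \emph{adjacent} if
they differ by a flip of $\tau$ or by moving $x$ a distance at most $1$. Their
traces are then near each other. If they are far from $K$ and one realization
lies in $U$, then the two are homotopic in $U$, by (F1) and asphericity.

\begin{lem}\label{lem:straighten}
Consider a sequence of surfaces of nonzero degree. Suppose that their genera,
and their numbers of boundary curves that are nontrivial in $\Gamma$, are
bounded. Suppose that each has a cell decomposition and a spanning tree such
that every edge and every tree path is a concatenation of boundedly many paths,
and that the lifts of all these paths have escaping hulls. Then there is an
escaping sequence of placements of nonzero degree on the surfaces obtained by
capping off the boundary curves that are trivial in $\Gamma$.
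\end{lem}
\begin{proof}
Cap off those curves inside the cusps. Cut the capped surface into a disk along
boundedly many loops at the root, or arcs between boundary curves, each made of
tree paths and one further edge. Add diagonals to get $\tau$. Each edge of
$\tau$ is homotopic to a bounded concatenation of the given paths. If there is
boundary, extend it at both ends by rays to the parabolic points. These rays
escape by Lemma \ref{lem:escape}. By (F1), the geodesics with the same endpoints
escape, and so do the homotopies to them. Hence the degree is preserved. The
capped surface is not a sphere or a disk. It is not an annulus either, since its
spanning arc would be void and its degree would be zero.
\end{proof}

\begin{prop}\label{prop:escaping}
There is an escaping sequence of placements of nonzero degree on a fixed
surface.
\end{prop}
\begin{proof}
Let $S_n$ be the component of $\partial\Omega_n$ that cuts off the tail of
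$\lambda$. A tube containing an $\eta/2$-thin point of $S_n$ contains either a
patch or all of $S_n$. So the points of $S_n$ that are not deep are covered by
boundedly many patches and tubes. Pass to a subsequence in which each of these
either stays in a compact set or escapes. There are then $j_0$ and
$j_n\ra\infty$ such that $K_{j_n+1}-K_{j_0}$ meets none of them.

By Lemma \ref{lem:meets} there is a ray in $V_{j_0}$ that starts in $N_\rho(H)$
and shares a tail with $\lambda$. For large $n$ it starts in $\Omega_n$, so its
intersection number with $S_n$ is $\pm1$. It contains no deep points, so it
meets $S_n$ only outside $K_{j_n+1}$. After a small perturbation of $K_{j_n}$,
some component $F_n$ of $S_n-\operatorname{int}K_{j_n}$ is therefore a surface
of nonzero degree. The genus of $S_n$ bounds both the genus of $F_n$ and the
number of its boundary curves that are essential in $S_n$.

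Triangulate $F_n$ so that each edge is $\eta$-thin or lies in a patch. Grow a
spanning tree in stages. Alternately add all vertices that can be reached by
$\eta$-thin edges, and all vertices of one new patch that the tree meets, using
paths near that patch. The number of stages is bounded. By Lemma
\ref{lem:escape}, Lemma \ref{lem:straighten} applies.
\end{proof}

Fix such a sequence $\mathcal P_n$ on a surface $S$ of least complexity.

\subsection{Necks}
Consider a placement on $S$ without void edges. Choose, equivariantly, a center
for each triangle. The \emph{special points} are the $\Gamma$-translates of
these centers and, if $S$ is closed, of $x$. They have boundedly many images in
$M$.

\begin{lem}\label{lem:neck}
The following holds if $L$ is large in terms of $X$ and $S$. Let $\sigma$ be a
segment of a lifted edge, with midpoint $m$. Suppose that $\sigma$ has length at
least $L$ and is at distance at least $L$ from the special points. Assume either
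\begin{itemize}
\item[(i)] $P=1$, and no nontrivial element moves both endpoints of $\sigma$ by
at most $L$, or
\item[(ii)] $P=P_\xi$, and $N_L(\sigma)\subset\Theta_\eta(\xi)$.
\end{itemize}
Then $S$ contains a simple closed normal curve $\nu$ that crosses this edge at
$m$, such that $\phi(\nu)\in P$ and the lift of $\nu$ through $m$ crosses edges
only near $Pm$. Each arc of $\nu$ lies between a corner of its triangle and the
center.
\end{lem}

We call $\nu$ a \emph{neck}. It is \emph{essential} if it neither bounds a disk
nor is parallel to the boundary.

\begin{proof}
Let $2\ell$ be the length of $\sigma$, and let $e_0=[a_0,b_0]$ be its edge. We
build a chain of lifted edges $e_i=[a_i,b_i]$, consecutive ones sharing a
triangle, that \emph{follow} $\sigma$. This means that they pass near both
endpoints of $\sigma$, in the same order.

Suppose that $e_i$ follows $\sigma$. The center of the next triangle is near
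$e_i$ and far from $\sigma$. So it lies beyond one end of $\sigma$, at a
distance $t_i\ge\ell+L-C$ from $m$. Say it lies toward $b_i$. Put $a_{i+1}=a_i$,
and let $b_{i+1}$ be the third vertex. Then $(b_i|b_{i+1})_m\ge t_i-C$.

Divide each edge of $\tau$ into unit intervals. The \emph{state} of $e_i$
consists of the oriented edge of $\tau$ that it covers and the interval
containing its point nearest to $m$. As long as no state has been repeated, at
most $C(S)$ of the numbers $t_i$ lie in any unit interval. Then (F3) shows that
\[ (a_0|a_{i+1})_m,\ (b_0|b_{i+1})_m\ \ge\ \ell+L-C(S)\ \ge\ \ell. \]
Thus $e_{i+1}$ follows $\sigma$, with a constant that does not depend on $i$.

The edges are compact or proper in $M$, so only finitely many states can occur.
At the first repetition we have $e_j=ge_i$, where $i<j$, $g\in\pi_1(S)$, and
$\phi(g)$ moves all points of $\sigma$ by at most $C$. Hence $\phi(g)\in P$. The
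predecessor of an edge in the chain is the only other side of the preceding
triangle that follows $\sigma$. Tracing backward, we get $e_{j-i}=ge_0$.
Crossing $e_0,\dots,e_{j-i-1}$ at their points nearest to $m$ therefore defines
a closed normal curve $\nu_0$. It has all the required properties except perhaps
simplicity.

Put $\nu_0$ in general position. If another lift of $\nu_0$ crosses the one we
have built, then the two cut off the same corner of a triangle at nearly the
same distance from the center. So the $\phi$-image of the deck transformation
relating them has a representative $\gamma$, modulo $P$ on both sides, that
carries $\sigma$ near itself. The orientation of $\sigma$ may be reversed. In
case (i) we get $\gamma^2=1$, so $\gamma=1$. In case (ii) we get $\gamma\in P$,
since the sets $\Theta_\eta(\xi)$ are disjoint.

Now smooth the crossings of $\nu_0$ to get disjoint normal curves, and let $\nu$
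be the one through $m$. Its lift lies in a connected union of lifts of $\nu_0$,
all related by elements with image in $P$. So $\nu$ is as required.
\end{proof}

\begin{lem}\label{lem:nocut}
There is a compact set $K'$ such that no placement on $S$ of nonzero degree
whose trace avoids $K'$ has a void edge or an essential neck.
\end{lem}
\begin{proof}
Otherwise there is an escaping sequence of such placements. Cut each realization
along the void edge or the neck. In case (ii) the neck can be sent to deep
points. In case (i) its lift can be sent near $m$, and we cap both sides by a
disk near $m$. The degree is additive, so one of the resulting surfaces has
nonzero degree. Its complexity is smaller than that of $S$.

Use the cell decomposition by pieces of triangles, and a spanning tree that
contains all but one edge of each boundary curve and each capped curve. Every
tree path is then a bounded concatenation of geodesic segments, paths of bounded
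diameter, and deep paths. Lemmas \ref{lem:escape} and \ref{lem:straighten} give
an escaping sequence of smaller complexity, a contradiction.
\end{proof}

For closed $S$, call a placement \emph{central} if for each $y\in X$ some edge
$e$ satisfies $d_{\phi(e)}(x)\le d_{\phi(e)}(y)+4c$. If $p$ and $p'$ are almost
minimal for two edges of $\tau$, then every $x\in[p,p']$ gives a central
placement. Indeed, $x$ lies close to $[p,y]$ or to $[p',y]$, and (F2) applies.
For $S$ with boundary, every placement counts as central.

\begin{prop}[Bounded diameter]\label{prop:bounded}
Consider a sequence of central placements on $S$, without void edges or
essential necks, whose traces meet a fixed compact set. Along a subsequence,
their realizations lie in the union of a fixed compact set and the cusps.
\end{prop}
\begin{proof}
We may assume that the image of each special point converges or escapes. Let $W$
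be a compact set containing the given one and the $(L+1)$-balls about the
limits. Only finitely many elements move a point of a given compact subset of
$X$ by at most $L$. By (F2) and Lemma \ref{lem:thin}, we can therefore choose a
compact set $W'\supset W$ so large that every geodesic segment from $W$ to the
frontier of $W'$ has one of two properties. Either it satisfies (i) of Lemma
\ref{lem:neck}, or it follows a ray from its initial point to a parabolic point
$\xi$ long enough to contain a segment satisfying (ii). For large $n$, the
special points are at distance at least $L$ from $W'-W$. So every crossing of
$W'-W$ by an edge produces a neck.

Suppose that $S$ is closed. An inessential normal curve is the link of the
vertex. It has boundedly many arcs, so for a suitable choice of lift all the
segments $[x,\phi(e)^{\pm1}x]$ pass within $C(S)$ of $m$. Since $m$ is at
distance at least $L$ from $\Gamma x$, we get
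\[ d_{\phi(e)}(m)\le d_{\phi(e)}(x)-2L+C(S) \]
for all $e$. For large $L$ this contradicts centrality. So there is no crossing,
and the trace, which is connected, lies in $W'$.

Suppose that $S$ has boundary. Then each neck is peripheral. Its image under
$\phi$ is nontrivial, so we are in case (ii). The edge therefore continues from
$W$ to $\xi$, and neither adjacent center lies beyond the neck. Hence an edge
meeting $W$ lies in the union of $W'$ and two rays to parabolic points. Each of
these rays starts over $W$, at a point moved at most $L$ by a nontrivial element
fixing its endpoint. By Lemma \ref{lem:thin}, the points near such rays are deep
outside a fixed compact set. The centers adjacent to the edge lie near $W'$, so
they are among the convergent special points. The other sides of their triangles
therefore meet $W$. By connectedness, every edge meets $W$, and the conclusion
follows.
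\end{proof}

\subsection{Moving the surfaces back}
Let $\phi_n$ be the homomorphism of $\mathcal P_n$. If $S$ is closed, we may
assume that the image of $\phi_n$ is not a nontrivial parabolic group. Otherwise
we could slide $x$ to the midpoint of a nontrivial edge and then along a ray to
the parabolic point. By (F2) and Lemma \ref{lem:escape} this would be an
escaping homotopy into a cusp, and the degree would be zero.

\begin{lem}\label{lem:target}
There is a compact set $K''$ such that the following holds for all large $n$. If
$S$ is closed, it has an essential simple closed curve $\alpha$ such that some
point over $K''$ is almost minimal for $\phi_n(\alpha)$. If $S$ has boundary, it
has an essential simple arc that is void or whose line passes over $K''$.
\end{lem}
\begin{proof}
Realize $\Delta$ by a graph with closed surfaces attached at its leaves. The
groups of the tori are parabolic. On each surface of higher genus, choose a
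nonseparating simple curve $\beta_i$ that represents a loxodromic $\gamma_i$.
Such a curve exists: otherwise two curves meeting once would represent
parabolics $a,b$ with different fixed points, and $a^kb$ would be loxodromic for
large $k$.

Represent each of the finitely many cusp groups of $U$ by a torus or by a loop
that meets the $\beta_i$ minimally. Realize $\phi_n$ by a map that is transverse
to the $\beta_i$ and whose boundary curves lie in these tori or cover these
loops. The preimage of the $\beta_i$ contains no inessential arcs and no
peripheral curves.

Suppose that it contains an essential arc. Up to translation, the endpoints of
the arc are $\xi$ and $\gamma_i^k\xi'$, where $\xi$ and $\xi'$ come from a fixed
finite set. If these endpoints are distinct, the line between them passes over a
fixed compact set.

Suppose that it contains an essential closed curve $\alpha$. Then
$\phi_n(\alpha)$ is conjugate to some $\gamma_i^k$. For closed $S$ we are done,
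by (F2). Otherwise take an arc from the boundary around $\alpha$ and back. Its
endpoints have the form $\xi,\gamma_i^k\xi$. It is void if $k=0$. If $k\ne0$,
its line passes over a fixed compact set, because $\langle\gamma_i\rangle$ acts
freely, properly and cocompactly on the complement of its fixed points in
$\partial X$.

In the remaining case we can homotope the map off the $\beta_i$. Their
complement is homotopy equivalent to a graph with tori at its leaves. Repeat the
argument with the midpoints of the edges in place of the $\beta_i$, and with
$\gamma_i=1$. If this also finds nothing, the image of $\phi_n$ is trivial or
parabolic. Then every arc is void or, for closed $S$, the image is trivial and
any $\alpha$ will do.
\end{proof}

\begin{prop}\label{prop:back}
Along a subsequence, the realizations of $\mathcal P_n$ are homotopic in $U$
into the union of a fixed compact set and the cusps.
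\end{prop}
\begin{proof}
Any two triangulations of the kind we use are related by flips \cite{Ha}. Choose
a flip sequence $\tau_0,\dots,\tau_k$ from the triangulation of $\mathcal P_n$
to one that has the curve or arc of Lemma \ref{lem:target} as an edge. If $S$
has boundary, this is a chain of adjacent placements.

If $S$ is closed, first slide $x$ to the midpoint $p_0$ of an edge. The traces
stay near the original one. For $1\le i\le k$, let $p_i$ be almost minimal for a
common edge of $\tau_{i-1}$ and $\tau_i$. Let $p_{k+1}$ lie over $K''$ and be
almost minimal for the edge given by the lemma. For each $i$ in turn, move $x$
along $[p_i,p_{i+1}]$ in steps of length at most $1$ using $\tau_i$, and then
make the next flip. This is a chain of adjacent central placements.

Take a compact set $W$ containing $K''$ and a large neighborhood of $K\cup K'$.
For large $n$, stop at the first placement that has a void edge or whose trace
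meets $W$. All traces up to that point avoid $K'$ and are far from $K$. So the
last realization is homotopic in $U$ to the first, and has nonzero degree. By
Lemma \ref{lem:nocut}, it has no void edge and no essential neck. Proposition
\ref{prop:bounded} now applies.
\end{proof}

\subsection{The contradiction}
Let $f_n$ be the escaping realizations of $\mathcal P_n$, and let
$F_n:S\times[0,1]\ra\operatorname{int}U$ be the homotopies of Proposition
\ref{prop:back}. Let $E$ be the union of $K_j\cap U$ and the cusps in $U$. Take
$j$ so large that $E$ is connected and contains $F_n(S\times1)$ for all $n$. By
Lemma \ref{lem:cusps}, $E$ is small. Let $\hat U\ra U$ be the cover associated
with the image of $\pi_1(E)$, and let $\hat E$ be the homeomorphic lift of $E$.

Lift $F_n$ so that $S\times1$ maps to $\hat E$. Then $\partial S\times[0,1]$
also maps to $\hat E$. The local degree of the lift is locally constant away
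from $\hat E$ and the lift of $f_n$. It vanishes on $\partial\hat U$.

Choose a point $y$ of $\lambda$ beyond which $\lambda$ stays in $V_j$. Join $y$
to $\partial U$ by a path that runs first in $V_j$ and then in $E$. Exactly one
lift of this path meets $\hat E$. Let $\hat y$ be its initial point. For large
$n$ the path misses $f_n$, so the local degree vanishes at every other lift of
$y$. The sum of the local degrees at all lifts of $y$ is, up to sign, the degree
of $f_n$. Hence the local degree at $\hat y$ is nonzero.

Now take any loop in $V_j$ based at $y$. It misses $E$, and it misses $f_n$ for
large $n$. So the local degree is constant along its lift from $\hat y$, and
that lift must end at $\hat y$. The image of $\pi_1(V_j)$ is therefore conjugate
into that of $\pi_1(E)$, and $V_j$ is small. This contradicts the choice of
$V_j$.

Thus $\pi_1(U)$ is finitely generated, and $M$ is tame by Tucker's theorem. \qed

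\end{document}
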